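\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[Sections over products of projective spaces]
{Sections over products of projective spaces, totally skew embeddings, and equipartitions}
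\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the generalized vector field problem over a product of any fixed number of real projective spaces, up to a logarithmic error. The underlying Borsuk--Ulam theorem also shows that the generic bound $4n+1$ for totally skew embeddings is asymptotically sharp for projective spaces and Grassmannians, and it proves the asymptotic form of Ramos's conjecture on equipartitions by any fixed number of hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

A section of a real line bundle over
$$
P=\RP^{d_1}\times\dots\times\RP^{d_k}
$$
is a continuous function on $\S^{d_1}\times\dots\times\S^{d_k}$ which is odd in some of the $k$ variables and even in the others. The components of a bilinear map are the basic example. This paper is concerned with the following question: \emph{For which line bundles $\lambda_1,\dots,\lambda_m$ over $P$ does every section of $\lambda_1\oplus\dots\oplus\lambda_m$ have a zero?} For $k=1$ the answer is the Borsuk--Ulam theorem. The case $k=2$ contains the immersion problem for real projective spaces, and it underlies the lower bounds of Ghomi and Tabachnikov \cite{GT} for totally skew disks.

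For $I\subset\{1,\dots,k\}$ put $d_I:=\sum_{i\in I}d_i$, and let $m_I$ be the number of the $\lambda_j$ which are pulled back from $\prod_{i\in I}\RP^{d_i}$. If $m_I>d_I$ for some $I$, then general position provides a section without zeros. In Section \ref{sec:vector} we prove a converse. All logarithms are to the base $2$.

\begin{thm}\label{thm:1}
For every $k$ there is a constant $C$ with the following property. If $\lambda_1,\dots,\lambda_m$ are nontrivial line bundles over $P$, and
$$
m_I\leq d_I-C\log(m+1)
$$
for all nonempty $I$, then every section of $\lambda_1\oplus\dots\oplus\lambda_m$ has a zero.
\end{thm}

The error term has the right order: Milgram's nonsingular bilinear maps \cite{Mi} show that it is needed when $k=2$ and $d_1=d_2=2^j-1$. The \emph{generalized vector field problem} asks for the number of independent sections of a sum of line bundles over a single projective space. Theorem \ref{thm:1} gives an answer over products.

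\begin{cor}\label{cor:span}
Let $\lambda_1,\dots,\lambda_m$ be any line bundles over $P$, and put $q_0:=\max_I(m_I-d_I)$, where $I$ may be empty. The greatest number $q$ of linearly independent sections of $\lambda_1\oplus\dots\oplus\lambda_m$ satisfies
$$
q_0\leq q\leq q_0+C\log(m+1),
$$
where $C$ depends only on $k$.
\end{cor}

An embedding of $M^n$ in $\R^N$ is \emph{totally skew} if tangent lines at distinct points never meet and are never parallel. Ghomi and Tabachnikov \cite{GT} asked for the least such dimension $N(M)$, and showed that a generic embedding in $\R^{4n+1}$ is totally skew. Barali\'c et al.\ \cite{BPSVZ} found that this is nearly optimal for certain projective spaces, products of them, and Grassmannians. Their bounds depend strongly on the binary digits of the dimension; for instance, they give $N(\RP^n)\geq4\cdot2^{\lfloor\log n\rfloor}-1$. In Section \ref{sec:skew} we treat all dimensions.

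\begin{thm}\label{thm:2}
Let $M$ be a product of Grassmannians $G_{p_a}(\R^{n_a})$ with $\sum p_a\leq p$, and let $n:=\dim M\geq2$. Then
$$
4n-C\log n\leq N(M)\leq4n+1,
$$
where $C$ depends only on $p$. More generally, suppose that $M$ is immersed in $\R^N$ so that the tangent spaces at any $q$ distinct points, translated to the origin, are linearly independent. Then $N\geq2qn-C\log n$, where $C$ depends only on $p$ and $q$.
\end{thm}

For $q=1$ this says that Whitney's immersion theorem is sharp for Grassmannians of $p$-planes up to a logarithmic term. For the bounds given by Stiefel--Whitney classes see \cite{HS}.

The next application is to the Gr\"unbaum--Hadwiger--Ramos problem. Let $\Delta(j,k)$ be the least $d$ such that, for any $j$ absolutely continuous probability measures on $\R^d$, there are $k$ hyperplanes which cut each measure into $2^k$ equal parts. Avis \cite{Av} and Ramos \cite{Ra} showed that $\Delta(j,k)\geq(2^k-1)j/k$, and Ramos conjectured that this bound, rounded up, is the answer. The best general upper bound known to us is
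$$
\Delta(j,k)\leq j+(2^{k-1}-1)2^{\lfloor\log j\rfloor},
$$
due to Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite{MVZ}; see \cite{BFHZ} for a survey. For large $k$ the ratio of the two bounds is of order $k$.

\begin{cor}\label{cor:ramos}
For every $k$ there is a constant $C$ such that, for all $j$,
$$
\frac{2^k-1}{k}\,j\leq\Delta(j,k)\leq\frac{2^k-1}{k}\,j+C\log(j+1).
$$
\end{cor}

All of these results come from one theorem on equivariant maps. Let $G:=(\Z/2)^k$, where $k\geq2$, and identify its group of real characters with $\Gamma:=\F_2^k$. The \emph{level} of a nonzero $\chi\in\Gamma$ is the largest $i$ with $\chi_i\neq0$. Let $U$ be a real representation of $G$ without trivial summands. We write $U_i$ for the sum of its summands of level $i$, and $U_L$ for the sum of those whose characters lie in a subspace $L\subset\Gamma$. Then $G$ acts freely on the product of unit spheres
$$
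\S(U):=S(U_1)\times\dots\times S(U_k).
$$

A \emph{chain} is a set, possibly empty, of proper nonzero subspaces of $\Gamma$ which is totally ordered by inclusion. A \emph{flag} is a chain with $k-1$ members. The \emph{standard flag} consists of the spans of the first $i$ basis vectors, $1\leq i<k$. A \emph{cycle} is a function from the set of flags to $\Q$ whose sum over the flags containing any given chain with $k-2$ members is zero. We call a family $\cF$ of proper nonzero subspaces \emph{admissible} if its union is not $\Gamma$, and there is a cycle which is supported on flags in $\cF$ and is nonzero on the standard flag. The following is proved in Sections \ref{sec:ct} and \ref{sec:euler}.

\begin{thm}\label{thm:3}
For every $k\geq2$ there is a constant $C$ with the following property. Let $U$ and $W$ be real representations of $G$ without trivial summands, with $\dim U\geq2$, and let $\cF$ be admissible. If
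$$
\dim W_L\leq\dim U_L-C\log\dim U\quad\text{for all $L\in\cF\cup\{\Gamma\}$,}
$$
then every continuous equivariant map $\S(U)\to W$ has a zero.
\end{thm}

We close with some remarks on earlier work and on the method. The classical obstruction to a nowhere zero section is the Euler class modulo $2$, a product of linear forms over $\F_2$. It often vanishes far below the general position bound. For two factors, Astey \cite{As} and Davis \cite{Da1} overcame this with Brown--Peterson theory, and Theorem \ref{thm:3} extends to all ranks the logarithmic form of Davis's strong nonimmersion theorem. See \cite{Da2} for tangent vector fields on a product of two projective spaces, and \cite{Min} for a recent analogue of \cite{Da1} at odd primes. Other bounds for totally skew embeddings and their relatives appear in \cite{Ha,No,Sto}.

For two factors the relevant integers are binomial coefficients, whose divisibility by $2$ is known. In higher rank they are coefficients of arbitrary products of linear forms. Moreover, the arrangement of all hyperplanes over $\F_2$ cannot be realized in characteristic zero when $k\geq3$. The main step of our proof, Proposition \ref{prop:ct}, uses crystalline cohomology to find a coefficient of small $2$-adic valuation near a prescribed one. It may be viewed as a $2$-adic relative of the theorem of Duistermaat and van der Kallen \cite{DK} on constant terms. The control of denominators in Lemma \ref{lem:deep} is the device of Abbott, Kedlaya and Roe \cite{AKR}. We then use Morava $E$-theory and Drinfeld's level structures \cite{Dr,St} to exchange each factor of $2$ for a bounded number of dimensions. This last step is close in spirit to the Conner--Floyd conjecture, proved by Ravenel and Wilson \cite{RW}.

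\section{Constant Terms Modulo Powers of Two}\label{sec:ct}

\subsection{}
Fix $k\geq2$ and put $r:=k-1$. Implied constants depend only on $k$. For $0\neq\chi\in\Gamma$ define the integral linear form
$$
\ell_\chi:=\sum_{i:\,\chi_i\neq0}x_i.
$$
Let $\cS$ be the graded ring obtained from $\Z[x_1,\dots,x_k]$ by inverting all $\ell_\chi$. For an integer vector $m=(m_\chi)_{\chi\neq0}$ and a subspace $L$ put
$$
\ell^m:=\prod_\chi\ell_\chi^{m_\chi},\qquad m(L):=\sum_{0\neq\chi\in L}m_\chi,\qquad|m|:=\sum_\chi|m_\chi|.
$$
Let $\Lambda$ be the lattice of those $m$ with $m(\Gamma)=0$. The monomials $\ell^m$, $m\in\Lambda$, span the degree zero part $\cS_0$. If $\chi$ has level $i$, we expand
\begin{equation}\label{eq:expand}
\ell_\chi^{-1}=\sum_{j\geq0}(x_i-\ell_\chi)^jx_i^{-j-1}.
\end{equation}
Then each $f\in\cS_0$ becomes an integral Laurent series in the ratios $x_i/x_{i+1}$. Let $\ct(f)$ be its constant term, and let $v(m)\in\{0,1,\dots,\infty\}$ be the $2$-adic valuation of $\ct(\ell^m)$.

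\begin{prop}\label{prop:ct}
Let $\cF$ be admissible, and let $m\in\Lambda$ satisfy $m(L)\leq0$ for all $L\in\cF$. Then there is $m'\in\Lambda$ such that both $|m'-2m|$ and $v(m')$ are $O(\log(|m|+2))$.
\end{prop}

We regard the constant term as a residue. We first find a cohomology class with nonzero residue which vanishes along the divisors indexed by $L\notin\cF$. Next we make it vanish to high order there, at the cost of a small power of $2$. Finally we represent it by $\ell^{2m}$ times a form with poles of small order.

\subsection{}
Let $Y$ be obtained from $\mathbf P^r$ over $\F_2$ by blowing up the strict transforms of all proper $\F_2$-rational linear subspaces, in order of increasing dimension. This is the wonderful model of De Concini and Procesi \cite{DP}, and we recall its structure. It is smooth and projective. The preimage of the union of the rational hyperplanes is a simple normal crossing divisor $D$. It has one component $D_L$ for each proper nonzero $L\subset\Gamma$, and the order of $\ell^m$ along $D_L$ is $m(L)$ for $m\in\Lambda$. The stratum $Z_\sigma:=\bigcap_{L\in\sigma}D_L$ is nonempty exactly when $\sigma$ is a chain. It is a rational point if $|\sigma|=r$, and a projective line if $|\sigma|=r-1$.

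For a chain $\sigma$ put $Y_\sigma:=Y-\bigcup_{L\notin\sigma}D_L$. The sets $Y_\phi$, for flags $\phi$, cover $Y$, and $Y_\sigma\cap Y_{\sigma'}=Y_{\sigma\cap\sigma'}$. To describe them, extend $\sigma$ to a flag $L_1\subset\dots\subset L_r$, and choose a basis $\beta_1,\dots,\beta_k$ of $\Gamma$ with $L_i=\langle\beta_1,\dots,\beta_i\rangle$. For
$$
\chi=\beta_i+\sum_{j<i}a_j\beta_j,\qquad a_j\in\{0,1\},
$$
define the integral polynomial
$$
\epsilon_\chi(t):=1+\sum_{j<i}a_j\,t_j\cdots t_{i-1}.
$$
Then
$$
Y_\sigma=\Spec\F_2\big[\,t_1,\dots,t_r,\ \epsilon_\chi^{-1}\ (\chi\neq0),\ t_i^{-1}\ (L_i\notin\sigma)\,\big],
$$
where $t_i$ is the reduction of $\tau_i:=\ell_{\beta_i}/\ell_{\beta_{i+1}}$. The forms $\ell_{\beta_j}$ have odd determinant. Hence, with $\chi$ and $i$ as above,
\begin{equation}\label{eq:h}
\ell_\chi/\ell_{\beta_i}=\epsilon_\chi(\tau)+2h_\chi,\qquad h_\chi\in(\tau_1\cdots\tau_r)^{-1}\Z_{(2)}[\tau].
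\end{equation}
For the standard flag $\phi_0$ we use the standard basis, so that $\tau_i=x_i/x_{i+1}$.

We embed $Y$ in a smooth toric scheme $X$ over the $2$-adic integers $\Z_2$. It is glued from
$$
X_\sigma:=\Spec\Z_2\big[\,y^a\ :\ a\in\Lambda,\ a(L)\geq0\text{ for }L\in\sigma\,\big],
$$
and the embedding is given by $y^a\mapsto\ell^a\bmod2$. Coordinates on $X_\sigma$ are $t_i:=y_{\beta_i}/y_{\beta_{i+1}}$, together with the units $y_\chi/y_{\beta_i}$ for $\chi$ outside the basis. In these coordinates $Y_\sigma$ is cut out by $2$ and the functions
$$
z_\chi:=y_\chi/y_{\beta_i}-\epsilon_\chi(t).
$$
The toric boundary $\partial$ of $X$ has one component for each $L$. On $X_\sigma$ the component for $L_i\in\sigma$ is $t_i=0$, and it cuts out $D_{L_i}$ on $Y$.

\subsection{}
Fix $s\geq1$ and work modulo $2^s$. Let $\cD$ be the divided power envelope of $Y$ in $X$. Let $\partial'$ be the sum of the components of $\partial$ with $L\notin\cF$. For $n\geq1$ consider the complex of sheaves on $Y$
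$$
K_n:=\cD\otimes\Omega^\bullet_X(\log\partial)(-n\partial').
$$
Its hypercohomology $H^*(K_n)$ is computed by the \v Cech complex of the affine cover $\{Y_\phi\}$. Put
$$
B_\sigma:=(\Z/2^s)\big[\,t_1,\dots,t_r,\ \epsilon_\chi^{-1}\ (\chi\neq0),\ t_i^{-1}\ (L_i\notin\sigma)\,\big].
$$
Then $\cD(Y_\sigma)$ is the divided power polynomial algebra over $B_\sigma$ in the variables $z_\chi$. So $K_n(Y_\sigma)$ is the tensor product of
\begin{equation}\label{eq:local}
\Big(\prod_{L_i\in\sigma-\cF}t_i^n\Big)B_\sigma\otimes{\textstyle\bigwedge}^\bullet(\dlog t_1,\dots,\dlog t_r)
\end{equation}
with the divided power de Rham complex in the $z_\chi$. The latter resolves $\Z/2^s$. Hence the inclusion of \eqref{eq:local} in $K_n(Y_\sigma)$ is a quasi-isomorphism.

In particular, a class $c\in H^r(K_n)$ is represented on $Y_{\phi_0}$ by a form $f(t)\dlog t_1\wedge\dots\wedge\dlog t_r$. Its \emph{residue} $\rho(c):=f(0)\in\Z/2^s$ is well defined, and is compatible with the inclusion $K_n\subset K_1$.

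\begin{lem}\label{lem:class}
There is an integer $s_0$, depending only on $k$, such that for every $s$ some class in $H^r(K_1)$ has residue $2^{s_0}$.
\end{lem}

\begin{proof}
We use two standard facts about a smooth projective variety $Z$ over $\F_2$. First, if $Z$ is embedded in a smooth $\Z_2$-scheme, then the de Rham complex of its divided power envelope computes its crystalline cohomology \cite[Theorem 7.1]{BO}. Second, the eigenvalues of Frobenius on $H^i_{\rm crys}(Z)\otimes\Q$ are algebraic numbers of complex absolute value $2^{i/2}$ \cite{KM}.

Filter $K_1$ by the number $j$ of logarithmic poles along $\partial-\partial'$. Let $X^\sigma$ be the intersection of the boundary components of $X$ indexed by $\sigma$. Taking residues gives
$$
\gr_j=\bigoplus_{\sigma\subset\cF,\ |\sigma|=j}\cD\otimes\Omega^{\bullet-j}_{X^\sigma}(\log\partial')(-\partial').
$$
The summand for $\sigma$ consists of the forms on $X^\sigma$ whose pullbacks to the components of $\partial'$ vanish. Up to the shift by $j$, it has the Mayer--Vietoris resolution by the complexes $\cD\otimes\Omega^\bullet_{X^{\sigma\cup\sigma'}}$, where $\sigma'$ is disjoint from $\cF$. These residue and restriction sequences stay exact after tensoring with $\cD$, by the product description above. Also, $\cD$ restricts on $X^{\sigma\cup\sigma'}$ to the envelope of $Z_{\sigma\cup\sigma'}$.

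So all the cohomology groups involved are finite. We may therefore pass to the inverse limit over $s$, and tensor with $\Q$, without losing exactness. We do so until the last paragraph of the proof.

The Frobenius lift $y^a\mapsto y^{2a}$ acts on the filtered complex. On $\gr_j$ it induces $2^j$ times the Frobenius of the strata. Thus it acts by $2^r$ on
$$
H^r(\gr_r)=\bigoplus_{\text{flags }\phi\subset\cF}\Q_2,
$$
while its eigenvalues on $H^{r+1}(\gr_j)$ have absolute value at most
$$
2^j\cdot2^{(r+1-j)/2}.
$$
This is less than $2^r$ for $j\leq r-2$. Consequently an element of $H^r(\gr_r)$ lifts to $H^r(K_1)$ as soon as its image under the connecting map to $H^{r+1}(\gr_{r-1})$ is zero.

The latter group is the sum of the groups $H^2_{\rm crys}(Z_\sigma)\otimes\Q=\Q_2$ of the projective lines $Z_\sigma$, where $\sigma\subset\cF$ and $|\sigma|=r-1$. The connecting map is the sum of the Gysin maps. It sends a flag $\phi$ to the class of the point $Z_\phi$ in each line $Z_{\phi-\{L\}}$, with a sign which depends only on $\dim L$. Hence it annihilates every cycle supported in $\cF$.

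By admissibility, some class in $H^r(K_1)$ has nonzero component at $\phi_0$, that is, nonzero residue. Clear denominators, multiply by a unit, and reduce modulo $2^s$. Since there are finitely many families $\cF$, one exponent $s_0$ serves for all.
\end{proof}

\begin{lem}\label{lem:deep}
The cokernel of $H^r(K_n)\to H^r(K_1)$ is annihilated by $2^{r(r+1)\lfloor\log n\rfloor}$.
\end{lem}

\begin{proof}
In \eqref{eq:local}, raise the exponents from $1$ to $n$ one variable at a time, and consider the quotient complex for the step at $t_i$. Modulo $t_i^n$, inverting $\epsilon_\chi$ is the same as inverting its value at $t_i=0$. So this quotient is a direct sum of complexes indexed by the exponent $a$ of $t_i$, where $1\leq a<n$. By Cartan's formula, contraction with $t_i\,\partial/\partial t_i$ is a nullhomotopy of multiplication by $a$ on the $a$-th summand. Hence the cohomology of the quotient is annihilated by $2^{\lfloor\log n\rfloor}$.

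There are at most $r$ steps, so $2^{r\lfloor\log n\rfloor}$ annihilates the cohomology of $K_1(Y_\sigma)/K_n(Y_\sigma)$ for each $\sigma$. The \v Cech spectral sequence then filters $H^r(K_1/K_n)$ with $r+1$ quotients, each annihilated by this number. The cokernel embeds in $H^r(K_1/K_n)$.
\end{proof}

\subsection{}
The Picard group of $Y$ is generated by the $D_L$, since that of $Y_\emptyset$ is trivial. The pullback of the union of the rational hyperplanes is a nef divisor which contains every $D_L$. So there is an ample divisor $H=\sum H_LD_L$ with all $H_L\geq2$. After replacing $H$ by a multiple, Serre's theorem gives
\begin{equation}\label{eq:serre}
H^q\big(Y,\Omega_Y^p(\log D)(iH)\big)=0\quad\text{for all $p$ and all $q,i\geq1$.}
\end{equation}
We fix such an $H$. It does not depend on $s$.

Put $A:=\cS_0/2^s$. By \eqref{eq:h}, the substitution $t=\tau$ identifies $B_\sigma$ with a subring of $A$, and $A=B_\sigma[(\tau_1\cdots\tau_r)^{-1}]$. This subring depends on the chosen basis, so we enlarge it. Let $\cA_\sigma\subset A$ be the additive span of the elements
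$$
2^i\ell^a,\qquad i\geq0,\quad a\in\Lambda,\quad a(L)\geq-iH_L\text{ for }L\in\sigma.
$$
It is a ring. Similarly, let $\cC^p_\sigma\subset\Omega_A^p$ be the span of the forms
$$
2^i\ell^a\dlog\ell^{b_1}\wedge\dots\wedge\dlog\ell^{b_p},\qquad a(L)\geq-(i+1)H_L\text{ for }L\in\sigma,
$$
where $i\geq0$ and $a,b_1,\dots,b_p\in\Lambda$. For every $b\in\Lambda$, $\ell^b\cC^\bullet_\sigma$ is a subcomplex of $\Omega_A^\bullet$. Put
$$
\omega:=\dlog(x_1/x_2)\wedge\dots\wedge\dlog(x_r/x_k).
$$

\begin{lem}\label{lem:lattice}
Write $\tau^{-H}:=\prod_i\tau_i^{-H_{L_i}}$.
\begin{enumerate}
\item[(i)] $\cA_\sigma=B_\sigma[2\tau^{-H}]$.
\item[(ii)] For each $p$, the \v Cech complex of $\sigma\mapsto\cC^p_\sigma$ for the cover $\{Y_\phi\}$ is exact in positive degrees.
\item[(iii)] Every element of $\bigcap_\phi\cC^r_\phi$ is an integral combination of forms $\ell^a\omega$ with $a\in\Lambda$ and $|a|=O(s)$.
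\end{enumerate}
\end{lem}

\begin{proof}
(i) Both rings contain the $\tau_i$, the $\tau_i^{-1}$ for $L_i\notin\sigma$, and the nilpotent element $2\tau^{-H}$. Hence both contain the nilpotent elements $2h_\chi$. By \eqref{eq:h}, $\epsilon_\chi(\tau)$ and $\ell_\chi/\ell_{\beta_i}$ are then units in both. It remains to observe that $\ell^a$ is $\prod_i\tau_i^{a(L_i)}$ times a monomial in the units $\ell_\chi/\ell_{\beta_i}$.

(ii) By (i), the derivations $\tau_i\,\partial/\partial\tau_i$ preserve $\cA_\sigma$. So each $\dlog\ell^b$ is an $\cA_\sigma$-linear combination of the $\dlog\tau_i$, and
$$
\cC^p_\sigma=\Big(\sum_{i\geq0}2^i\tau^{-(i+1)H}B_\sigma\Big)\otimes{\textstyle\bigwedge}^p(\dlog\tau_1,\dots,\dlog\tau_r).
$$
Filter this group by its intersections with $2^i\Omega_A^p$, for $0\leq i<s$. Modulo $2^{i+1}$, the coefficients of any of its elements lie in $\tau^{-(i+1)H}B_\sigma$. An element of this last module which is divisible by $2^i$ in $A$ is already divisible by $2^i$ in the module, because the $\tau_j$ are not zero divisors in $B_\sigma/2^i$. Therefore the $i$-th quotient of the filtration is
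$$
H^0\big(Y_\sigma,\Omega^p_Y(\log D)((i+1)H)\big),
$$
as a subspace of $2^i\Omega_A^p/2^{i+1}\Omega_A^p=\Omega^p_{A/2}$. This identification commutes with restriction, so \eqref{eq:serre} gives (ii).

(iii) Write the element as $f\omega$. It lies in $\cC^r_\sigma$ for each chain $\sigma=\{\langle\chi\rangle\}$. Further, $\dlog\tau_1\wedge\dots\wedge\dlog\tau_r$ is an odd multiple of
$$
\frac{x_1\cdots x_k}{\ell_{\beta_1}\cdots\ell_{\beta_k}}\,\omega.
$$
So, with $j:=1+s\max H_L$, the function $f\prod_\psi\ell_\psi^j$ can be written without $\ell_\chi$ in the denominator, for each $\chi$. Such a function is a polynomial. This holds modulo $2$ by unique factorization, and then modulo $2^s$ by induction. The polynomial is homogeneous of degree $(2^k-1)j=O(s)$, and each $x_i$ is one of the $\ell_\chi$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ct}}
Take
$$
n:=|m|+1,\qquad s:=s_0+r(r+1)\lfloor\log n\rfloor+r+1.
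$$
By Lemmas \ref{lem:class} and \ref{lem:deep}, there is $c\in H^r(K_n)$ with $2^r\rho(c)\neq0$ in $\Z/2^s$.

Consider the substitution $\Phi(y^a):=\ell^{2a}$. It sends $t_i$ to $\tau_i^2$. By \eqref{eq:h},
$$
\Phi(z_\chi)=\big(\epsilon_\chi(\tau)^2-\epsilon_\chi(\tau_1^2,\dots,\tau_r^2)\big)+4h_\chi\epsilon_\chi(\tau)+4h_\chi^2.
$$
This lies in $2\cA_\sigma$, by Lemma \ref{lem:lattice}(i) and because $H_L\geq2$. The ideal $2A$ has the divided powers $(2w)^{[j]}=(2^j/j!)w^j$. So $\Phi$ extends canonically to a homomorphism $\cD(Y_\sigma)\to A$, with image in $\cA_\sigma$.

We have $m(L)\leq0$ for $L\in\cF$, and $m(L)\leq n$ for all other $L$. Thus each section of $K_n$ over $Y_\sigma$ is $y^m$ times a logarithmic form, and $\Phi$ gives compatible maps of complexes
$$
K_n(Y_\sigma)\longrightarrow\ell^{2m}\cC^\bullet_\sigma.
$$
By Lemma \ref{lem:lattice}(ii), the class $\Phi(c)$ in the total \v Cech complex is represented by a single form $\eta\in\ell^{2m}\bigcap_\phi\cC_\phi^r$.

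Define $\Res(f\omega):=\ct(f)$ for $f\in A$. This functional vanishes on exact forms. On $Y_{\phi_0}$ the class $c$ is represented by $f(t)\dlog t_1\wedge\dots\wedge\dlog t_r$, with $f(0)=\rho(c)$. So $\eta$ differs from $2^rf(\tau_1^2,\dots,\tau_r^2)\,\omega$ by an exact form, and
$$
\Res\eta=2^r\rho(c)\neq0.
$$
By Lemma \ref{lem:lattice}(iii), some $a\in\Lambda$ with $|a|=O(s)$ has $\ct(\ell^{2m+a})\not\equiv0$ modulo $2^s$. Take $m':=2m+a$.\qed

\section{Euler Classes: Proof of Theorem \ref{thm:3}}\label{sec:euler}

\subsection{}
Let $E$ be the Morava $E$-theory of a formal group of height $k$ over $\overline\F_2$. It is an even periodic $E_\infty$ ring spectrum \cite{GH} with $E^0=\cO[[u_1,\dots,u_{k-1}]]$, where $\cO$ is the ring of Witt vectors of $\overline\F_2$. Let $T:=(\S^1)^k\supset G$, so that $E^0(BT)=E^0[[x_1,\dots,x_k]]$. Regard each $\chi\in\Gamma$ as a weight of $T$ with entries $0$ and $1$. Its Euler class $e_\chi$ is the formal sum of the $x_i$ with $\chi_i\neq0$.

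We use the following theorem of Drinfeld \cite[Proposition 4.3]{Dr}; see also \cite{St}. The ring $R$ which classifies full level $2$ structures on the formal group of $E$ is a quotient of $E^0[[x_1,\dots,x_k]]$. It is a regular local ring of dimension $k$, with maximal ideal $(x_1,\dots,x_k)$. In $R$ we have $[2](x_i)=0$, and the series $[2](t)$ is a unit times $\prod_{\chi\in\Gamma}(t-e_\chi)$. Comparing linear terms gives
\begin{equation}\label{eq:two}
2=\text{unit}\cdot\prod_{\chi\neq0}e_\chi\quad\text{in }R.
\end{equation}

Given vectors $a,b$ of nonnegative integers, put $e^b:=\prod e_\chi^{b_\chi}$, and let $p_i$ be the product of the $e_\chi^{a_\chi}$ over all $\chi$ of level $i$.

\begin{lem}\label{lem:ideal}
Let $U=\bigoplus2a_\chi\,\chi$ and $W=\bigoplus2b_\chi\,\chi$. If some equivariant map $\S(U)\to W$ has no zero, then $e^b\in(p_1,\dots,p_k)$ in $R$.
\end{lem}

\begin{proof}
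We may assume that all $U_i$ are nonzero, since otherwise some $p_i$ is $1$. Both $U$ and $W$ are restrictions of complex representations of $T$. The action of $T$ on $\S(U)$ is free, and $\S(U)/T$ is a tower of complex projective bundles. Let $Q$ be the $E_\infty$ ring spectrum of $E$-valued cochains on $\S(U)/T$. Its homotopy is concentrated in even degrees, and
$$
\pi_0Q=E^0[[x]]/(p_1,\dots,p_k).
$$

The local rings $E^0[[x]]$ and $R$ are regular, of dimensions $2k$ and $k$. So the kernel of $E^0[[x]]\to R$ is generated by $k$ elements $f_1,\dots,f_k$. The initial form of $p_i$ in the associated graded ring $\overline\F_2[x]$ of $R$ involves only $x_1,\dots,x_i$, and is monic in $x_i$. Hence the $f_i$ and the $p_i$ together are a system of parameters of $E^0[[x]]$, and form a regular sequence in any order.

It follows that the $Q$-module
$$
V:=Q/f_1\wedge_Q\dots\wedge_QQ/f_k
$$
has $\pi_0V=R/(p_1,\dots,p_k)$. The quotient of an even $E_\infty$ ring spectrum by an element which is not a zero divisor admits a unital multiplication in the homotopy category of modules \cite[Theorem V.4.1]{EKMM}. So $V$ admits one too. Since $[2](x_i)$ vanishes in $\pi_0V$, multiplication by $[2](x_i)$ on $V$ is nullhomotopic. Therefore $V\to V\wedge_QQ'$ has a left inverse, where
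$$
Q':=Q/[2](x_1)\wedge_Q\dots\wedge_QQ/[2](x_k).
$$

The map $\S(U)/G\to\S(U)/T$ is a fiber product of $k$ circle bundles, with Euler classes $[2](x_i)$. By the Gysin cofiber sequences, $Q'$ is the $Q$-module of cochains on $\S(U)/G$. The hypothesis gives a nowhere zero section of the bundle associated with $W$ over $\S(U)/G$. So its Euler class $e^b$ vanishes in $\pi_0Q'$. Then $e^b$ vanishes in $\pi_0(V\wedge_QQ')$, and hence in $\pi_0V$.
\end{proof}

\subsection{}
Next we define a functional which detects the ideal in Lemma \ref{lem:ideal}. The map $\cO[[x]]\to R$ is onto. Choose lifts $\tilde e_\chi\in\cO[[x]]$ of the $e_\chi$ with $\tilde e_\chi\equiv\ell_\chi$ modulo $(x)^2$, taking $x_i$ when $\chi$ is the $i$-th basis vector. Let $\one$ be the vector with all entries $1$. By \eqref{eq:two} there is a unit $u\in\cO[[x]]$ such that
$$
g:=u\,\tilde e^{\,\one}
$$
maps to $2$. Then $R=\cO[[x]]/(2-g)$, because both sides are regular local rings of dimension $k$.

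Let $\widehat\cS$ be the ring of series $\sum_{j\geq j_0}f_j$, with $f_j\in\cO\otimes\cS_j$. It contains $\cO[[x]]$, and the $\tilde e_\chi$ are units in it. Extend $\ct$ to $\widehat\cS$ by applying it to the term of degree zero. Define
$$
\Theta(f):=\sum_{j\geq0}2^{-j-1}\ct(g^jf)\in\cO[1/2].
$$
The sum is finite, and
\begin{equation}\label{eq:theta}
\Theta\big((2-g)f\big)=\ct(f)\in\cO.
\end{equation}
Inequalities between vectors are meant entry by entry.

\begin{lem}\label{lem:integral}
If $e^b\in(p_1,\dots,p_k)$ in $R$, then $\Theta(\tilde e^{\,m})\in\cO$ for every integer vector $m\geq b-a+\one$.
\end{lem}

\begin{proof}
Let $\tilde p_i$ be the product of the $\tilde e_\chi^{\,a_\chi}$ over $\chi$ of level $i$. By hypothesis, $\tilde e^{\,m}$ is an $\cO[[x]]$-linear combination of the elements
$$
x_1\cdots x_k\,(2-g)\,\tilde e^{\,-a}\qquad\text{and}\qquad x_1\cdots x_k\,\tilde p_i\,\tilde e^{\,-a}.
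$$
On multiples of the first, $\Theta$ is integral by \eqref{eq:theta}. In a multiple of the second, each homogeneous term is $x_i$ times a fraction with no form of level $i$ in its denominator. By \eqref{eq:expand}, its expansion contains only positive powers of $x_i$. So $\Theta$ vanishes on these multiples.
\end{proof}

\begin{lem}\label{lem:nonintegral}
There is a constant $C_1$, depending only on $k$, such that for every $m$ as in Proposition \ref{prop:ct} there is an integer vector
$$
m''\geq2m-C_1\log(|m|+2)\,\one
$$
with $\Theta(\tilde e^{\,m''})\notin\cO$.
\end{lem}

\begin{proof}
Let $m'$ be given by Proposition \ref{prop:ct}, and put $s:=v(m')$ and $\kappa:=2^k-1$. Choose $m^*\in\Lambda$ which minimizes the function
$$
\Lambda\ni a\longmapsto v(a)+\frac{|a-m'|}{8\kappa}.
$$
Then $v(m^*)\leq s$ and $|m^*-m'|\leq8\kappa s$. By the triangle inequality,
\begin{equation}\label{eq:min}
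v(a)\geq v(m^*)-\frac{|a-m^*|}{8\kappa}\quad\text{for all $a\in\Lambda$.}
\end{equation}
The vector $m'':=m^*-s\one$ satisfies the required inequality for a suitable $C_1$, and
\begin{equation}\label{eq:sum}
\Theta(\tilde e^{\,m''})=2^{-s-1}\sum_{i=0}^s2^i\ct\big(u^{s-i}\,\tilde e^{\,m^*-i\one}\big).
\end{equation}
The summand with $i=0$ has valuation exactly $v(m^*)$.

The term of degree $d$ in $\tilde e_\chi/\ell_\chi$ is an $\cO$-linear combination of monomials $\ell^a$ with $|a|\leq3d$. The same holds for $u$, and for all products and inverses of these series. Since $\ell^{m^*-i\one}$ has degree $-\kappa i$, the degree zero term of $u^{s-i}\tilde e^{\,m^*-i\one}$ is a combination of monomials $\ell^a$ with $|a-m^*|\leq4\kappa i$. By \eqref{eq:min}, the $i$-th summand in \eqref{eq:sum} has valuation at least $v(m^*)+i/2$. So $\Theta(\tilde e^{\,m''})$ has valuation $v(m^*)-s-1<0$.
\end{proof}

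\subsection{}
We now prove Theorem \ref{thm:3}. Put $n:=\dim U$, and suppose that some equivariant map $\S(U)\to W$ has no zero. Round the multiplicities in $U$ down to even numbers $2a_\chi$, and those in $W$ up to even numbers $2b_\chi$. Restricting the source and enlarging the target creates no zeros. So, with $\mu:=b-a$, Lemmas \ref{lem:ideal} and \ref{lem:integral} give
\begin{equation}\label{eq:all}
\Theta(\tilde e^{\,m''})\in\cO\quad\text{for all $m''\geq\mu+\one$.}
\end{equation}

Let $h:=\lceil C_1\log(n+2)\rceil+1$, and put $m_\chi:=\lceil\mu_\chi/2\rceil+h$. For $L\in\cF\cup\{\Gamma\}$ the hypothesis yields
$$
m(L)\leq-\tfrac14C\log n+2^k(h+1).
$$
This is nonpositive for all $n\geq2$ if $C$ is large enough. Choose a character which lies in no member of $\cF$, and increase the corresponding entry of $m$ until $m(\Gamma)=0$. Now $m$ satisfies the hypotheses of Proposition \ref{prop:ct}. Its negative entries have total absolute value at most $n/4$, so $|m|\leq n$.

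Lemma \ref{lem:nonintegral} gives a vector $m''\geq2m-h\one\geq\mu+\one$ with $\Theta(\tilde e^{\,m''})\notin\cO$. This contradicts \eqref{eq:all}.\qed

\section{The Vector Field Problem:\\ Proof of Theorem \ref{thm:1} and Its Corollaries}\label{sec:vector}

\subsection{}
For $k=1$, Theorem \ref{thm:1} follows from the Borsuk--Ulam theorem. Let $k\geq2$, and let $\cF$ consist of the proper nonzero coordinate subspaces of $\Gamma$. Its nonempty chains form the barycentric subdivision of the boundary of a $(k-1)$-simplex. The fundamental class of this sphere is a cycle with value $\pm1$ on each flag in $\cF$. No member of $\cF$ contains $(1,\dots,1)$. So $\cF$ is admissible.

Put $c:=\lceil C\log(m+1)\rceil$. Replacing each $d_i$ by $\min(d_i,m+c)$ preserves the hypotheses, and it is enough to find a zero on the smaller product. Let $U_i$ be the sum of $d_i+1$ copies of the $i$-th basis character. Then $\S(U)/G=P$, and a section of $\lambda_1\oplus\dots\oplus\lambda_m$ is an equivariant map from $\S(U)$ to a representation $W$ without trivial summands. For the coordinate subspace $L$ which corresponds to $I\neq\emptyset$,
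$$
\dim W_L=m_I\leq d_I-c\leq\dim U_L-c.
$$
Also $\dim U\leq k(m+c+1)$. The ratio $c/\log(k(m+c+1))$ tends to infinity with $C$, uniformly in $m\geq1$. So Theorem \ref{thm:3} applies once $C$ is large.\qed

\subsection{Proof of Corollary \ref{cor:span}}
A bundle of rank $m_I$ over a complex of dimension $d_I$ has at least $m_I-d_I$ independent sections. This gives the lower bound.

For the upper bound put $c:=\lceil C'\log(m+1)\rceil$, where $C'$ serves in Theorem \ref{thm:1} for up to $k+1$ factors. Replace each factor with $d_i<c$ by a point. The restricted bundle still has $q$ independent sections $s_1,\dots,s_q$, and $q_0$ increases by at most $kc$.

We may assume that $q\geq1$. Let $\xi$ be the canonical line bundle over $\RP^{q-1}$. For $w\in\S^{q-1}$, the sum $\sum w_js_j$ defines a nowhere zero section of $\bigoplus_j\lambda_j\otimes\xi$ over the product of the remaining factors with $\RP^{q-1}$. Each of these line bundles is nontrivial on the new factor. So the inequality in Theorem \ref{thm:1} holds for all nonempty index sets which omit that factor, and it must fail for one which includes it. Therefore $q-1-c<q_0+kc$.\qed

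\subsection{Proof of Corollary \ref{cor:ramos}}
The lower bound is in \cite{Av,Ra}. For the upper bound we use the standard test map \cite{Ra}. For $v=(a,b)\in\S^d\subset\R^d\times\R$, let $h_v(z)$ be the sign of $\langle a,z\rangle+b$. For each of the $j$ measures $\mu$, and each nonempty $J\subset\{1,\dots,k\}$, the function
$$
(v_1,\dots,v_k)\longmapsto\int_{\R^d}\prod_{i\in J}h_{v_i}\,d\mu
$$
is continuous. It is odd in the $v_i$ with $i\in J$, and even in the others. At a common zero of these functions no $h_{v_i}$ is constant, so each $v_i$ defines a hyperplane. By Fourier inversion on $\{\pm1\}^k$, each of the $2^k$ regions then has measure $2^{-k}$ for each $\mu$.

Here $m_I=(2^{|I|}-1)j$ and $d_I=|I|d$. Since $(2^i-1)/i$ increases with $i$, Theorem \ref{thm:1} provides a common zero as soon as
$$
d\geq\frac{2^k-1}{k}\,j+C\log(2^kj).
$$
This is the required bound, after enlarging $C$.\qed

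\section{Totally Skew Grassmannians:\\ Proof of Theorem \ref{thm:2}}\label{sec:skew}

\subsection{}
We need a second admissible family. Let $k=r+1$, and write $\alpha_1,\dots,\alpha_r,\gamma$ for the standard basis of $\Gamma$. Let $\cF$ consist of the subspaces
$$
\big\langle\,\alpha_i+\delta_i\gamma\ :\ i\in I\,\big\rangle,\qquad\emptyset\neq I\subset\{1,\dots,r\},\quad\delta_i\in\F_2.
$$
Under inclusion, this is the face poset of the boundary of the $r$-dimensional cross-polytope. The fundamental class of that sphere is a cycle which is nonzero on every flag in $\cF$, including the standard one. No member of $\cF$ contains $\gamma$. So $\cF$ is admissible.

\subsection{}
The upper bound in Theorem \ref{thm:2} is \cite[Theorem 1.1]{GT}. A totally skew embedding satisfies the independence condition with $q=2$. So it suffices to prove the last assertion. Let $f\colon M\to\R^N$ be an immersion as in that assertion, and put
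$$
c:=C'\log\big(2pq(n+p)\big)+2(pq)^2,
$$
where $C'$ serves in Theorem \ref{thm:3} for all $k\leq pq+1$. Replace each factor of $M$ with $n_a<c$ by a point, and restrict $f$. This lowers the dimension by at most $pc$. Omit the factors which are points. If none remain, then $n\leq pc$ and there is nothing to prove.

Let $r:=q\sum p_a$, where the sum is over the remaining factors. Divide $\{1,\dots,r\}$ into blocks $I_{a,j}$ of size $p_a$, for $1\leq j\leq q$. For $i\in I_{a,j}$ take variables $v_i,w_i\in\R^{n_a}$, on which $G$ acts by the characters $\alpha_i$ and $\alpha_i+\gamma$ respectively. These make up a representation $U$ with
$$
2q(n-pc)\leq\dim U\leq2pq(n+p).
$$
The space $\S(U)$ is given by $|v_i|=1$ for all $i$, and $\sum|w_i|^2=1$.

Consider the functions $\langle v_i,v_{i'}\rangle$, for $i<i'$, and $\langle v_i,w_{i'}\rangle$, where in both cases $i$ and $i'$ belong to the same factor of $M$. There are at most $2r^2$ of them, and each transforms by a nontrivial character. Let $Z\subset\S(U)$ be their common zero set.

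At a point of $Z$, the vectors $v_i$, $i\in I_{a,j}$, are an orthonormal basis of a plane $P_{a,j}$. The points $P_j:=(P_{a,j})_a$ of $M$, for $1\leq j\leq q$, are distinct, since they are orthogonal in each factor. The assignments $v_i\mapsto w_i$ define linear maps $P_{a,j}\to P_{a,j}^\perp$. Hence they define tangent vectors $\zeta_j\in T_{P_j}M$, which are not all zero. By the hypothesis on $f$,
$$
\sum_{j=1}^qdf_{P_j}(\zeta_j)\neq0.
$$
This map $Z\to\R^N$ transforms by the character $\gamma$. Extend it equivariantly to $\S(U)$, by Tietze's theorem and averaging. Together with the inner products, it gives an equivariant map $\S(U)\to W$ without zeros, where $\dim W\leq N+2r^2$.

For $L\in\cF$ we have $\dim W_L\leq2r^2$ and $\dim U_L\geq c$. So the inequality of Theorem \ref{thm:3} holds for all these $L$, and it must fail for $L=\Gamma$. Therefore
$$
N>\dim U-c\geq2qn-(2pq+1)c,
$$
and $c=O(\log n)$ for fixed $p$ and $q$.\qed

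\begin{note}
We have not computed the constants. Our results do not give the exact value of $\Delta(j,k)$, and they do not improve the known bounds for totally skew disks.
\end{note}

\end{document}
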